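# The Dirichlet spectrum of the p-Laplacian can be uncountable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1<p<2$ and $N\ge2$ we construct a bounded domain in $\mathbb R^N$ on which the spectrum of the Dirichlet $p$-Laplacian contains a Cantor set. For $2<p\le N$ we construct a bounded domain, smooth except at one boundary point, on which the spectrum is not discrete. The equation has no weight or potential.

## 1. Introduction

For a bounded domain $\Omega\subset\mathbb R^N$, let $\sigma_p(\Omega)$ be the set of $\lambda$ for which
$$-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W_0^{1,p}(\Omega)\setminus\{0\},$$
has a solution. This set is closed and contains the Ljusternik–Schnirelman (LS) sequence $\lambda_k\to\infty$. It is discrete if $p=2$ or $N=1$. Whether it is always discrete, or at least countable, is a long-standing question [14, p. 194], [4]. The closest results known to me are these.

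- Fučík, Nečas, Souček and Souček [11] proved countability under analyticity hypotheses that do not cover this problem.
- Binding and Rynne [3] obtained any finite number of non-LS eigenvalues, using weights or potentials and periodic or Neumann conditions.
- Brasco and Franzina [6] obtained a non-discrete spectrum for a different problem, with an $L^q$ constraint, $q<p$, on disconnected sets.
- Bobkov [4] obtained a non-LS eigenvalue for the problem above, on planar rectangles with $p>2$ close to $2$. He records both discreteness and countability as unknown.
- Colbrook [8] proved that on a finite graph the spectrum is finite.

**Theorem.** *Let $N\ge2$, $1<p\le N$ and $p\ne2$. There is a bounded connected open set $\Omega\subset\mathbb R^N$ with the following properties. It is a ball minus countably many disjoint closed balls and a compact set $K$ of zero $p$-capacity. The removed balls accumulate only on $K$.*

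*(a) If $p<2$, then $\sigma_p(\Omega)$ contains a Cantor set.*

*(b) If $p>2$, then $K$ is a point and $\sigma_p(\Omega)$ contains a bounded strictly increasing sequence.*

Thus both questions have a negative answer for bounded domains. In particular, for all these $p$ there are infinitely many non-LS eigenvalues. The theorem does not cover smooth domains or $p>N$, and it does not decide countability for $p>2$.

**Method.** Like Benevieri, Calamai, Furi and Pera [1], we treat eigenpoints as zeros of a map. In their setting an eigenpoint carries a degree that makes it persist under perturbation, and the twin eigenpoints $(\lambda,\pm x)$ have equal degrees, so they do not cancel. Their Fredholm degree does not apply to $\Delta_p$. We replace it by the one-dimensional Brouwer degree of a reduced function $h$.

We place a thin potential along the nodal set of an eigenfunction $u$. The blown-up problem is odd and has twin solutions $\pm\psi$. These give different eigenfunctions, close to $u\pm\eta\psi$, which persist when the potential is replaced by small holes. For $p<2$ both twins can be split again. For $p>2$ we keep one twin and continue from a fold near the other.

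## 2. Notation and tools

Write $x=(x',x_N)$, $r=|x|$ and $P=(0,1)$. All sets and functions are invariant under $x'\mapsto-x'$. By averaging, it is enough to test equations with such functions. Functions are extended by zero.

Put $\langle\xi\rangle=|\xi|^{p-2}\xi$, and let $M(\xi)$ be the derivative of this map. For numbers or vectors put
$$\beta(\xi,\zeta)=|\xi|^p-|\zeta|^p-p\langle\zeta\rangle\cdot(\xi-\zeta),\qquad b(z)=\beta(1+|z|,1).$$
We use the standard equivalences
$$\beta(\xi,\zeta)\asymp(|\zeta|+|\xi-\zeta|)^{p-2}|\xi-\zeta|^2\asymp\big||\xi|^{\frac{p-2}2}\xi-|\zeta|^{\frac{p-2}2}\zeta\big|^2 .$$
Young's inequality gives, for $s,t\ge0$, $L\ge1$ and $\kappa>0$,
$$L\,b'(s)\,t\le\kappa\, b(t)+C_\kappa L^{\max(2,p')}b(s).\tag{1}$$

We use three known tools.

**(T1)** Bounded solutions of $-\Delta_pv=f$ satisfy interior $C^{1,\alpha}$ estimates if $f\in L^q$ with $q$ large [10]. With zero boundary values, these hold up to a smooth boundary near which $f$ is bounded [13]. The strong maximum principle and Hopf's lemma hold with bounded potentials [16]. A nonnegative potential does not affect the usual $L^\infty$ bound.

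**(T2)** Local boundedness, Hölder and Harnack estimates hold for uniformly elliptic linear equations whose potential and source are divergences of bounded fields [12, Ch. 8]. This includes $|u|^{p-2}$ where $u\in C^1$ and $\nabla u\neq0$, bounded densities on a $C^1$ graph, and functions with $\sup_{x'}\int|f|\,dx_N<\infty$.

**(T3)** Let $1<p\le N$. Let $V$ be a positive constant on each of finitely many disjoint closed cubes in $\Omega$, and zero elsewhere. One can remove periodic arrays of disjoint closed balls from these cubes so that $\int|\nabla w|^p$ on $W_0^{1,p}(\Omega_n)$ $\Gamma$-converges in $L^p$ to $\int|\nabla w|^p+V|w|^p$ on $W_0^{1,p}(\Omega)$. This is the "strange term" of Cioranescu and Murat [7]; see [2] for $p<N$ and [5] for $p=N$.

Finally, if $-\Delta_pu+(V-\lambda)\langle u\rangle=0$ and $M=M(\nabla u)$, then where $u\ne0$
$$M\nabla\varphi\cdot\nabla\varphi+(p-1)(V-\lambda)|u|^{p-2}\varphi^2=u^2M\nabla\tfrac\varphi u\cdot\nabla\tfrac\varphi u+(p-1)\operatorname{div}\big(\langle\nabla u\rangle\tfrac{\varphi^2}u\big).\tag{2}$$

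## 3. A radial model

Let $S\Subset A$ be open shells around the unit sphere. Let $u_0$ be a radial solution of $-\Delta_pu_0+V_0\langle u_0\rangle=\lambda_0\langle u_0\rangle$ with $V_0=0$ on $S$. With $M_0=M(\nabla u_0)$ and $\mathbf n$ the outer normal, put
$$\begin{aligned}Q_0(\varphi)={}&\int_S\big(M_0\nabla\varphi\cdot\nabla\varphi-(p-1)\lambda_0|u_0|^{p-2}\varphi^2\big)-(p-1)\int_{\partial S}\langle\nabla u_0\rangle\cdot\mathbf n\,\frac{\varphi^2}{u_0}\\&+\int_{A\setminus S}u_0^2M_0\nabla\tfrac\varphi{u_0}\cdot\nabla\tfrac\varphi{u_0}.\end{aligned}$$

**Lemma 1.** *There are $\lambda_0,c_0>0$, shells $S\Subset A$, a small ball $O\Subset S$ centred at $P$, functionals $\ell_i(w)=\int g_iw$ with $g_i\in C_c^\infty(S\setminus\bar O)$ for $i=0,1,2$, and a function $\varphi_0\in C^1(\bar S)$, odd in $x_N$ and positive on $\bar O$, with the following property.*

*For each $\varepsilon>0$ there are a shell $\Omega_0\Supset A$, a bounded radial $V_0\ge0$ compactly supported in $A\setminus\bar S$, and a radial solution $u_0\in W_0^{1,p}(\Omega_0)$ such that:*

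- **(M0)** *$u_0$ has the sign of $r-1$, $\partial_ru_0>0$ on $\bar A$, and $u_0|_S$ does not depend on $\varepsilon$. The function $\varphi_0$ solves the linearised equation in $S$. The functions $g_0,g_2$ are supported in $\{r>1\}$, and $g_1\ge0$ in $\{r<1\}$. Also $\ell_0(u_0)=1$, $\ell_1(u_0)<0$, $\ell_2(u_0)=0$ and $\ell(\varphi_0)=(0,0,1)$.*
- **(M1)** *If $\varphi\in H^1(A)$ and $\ell_0(\varphi)=\ell_1(\varphi)=0$, then*
$$Q_0(\varphi)\ge c_0\|\varphi-\ell_2(\varphi)\varphi_0\|^2_{H^1(S)}-\varepsilon\,\ell_2(\varphi)^2.$$
- **(M2)** *$\varphi_0$ has a Lipschitz extension $\varphi_1$, compactly supported in $A$, with $Q_0(\varphi_1)<0$.*

*Proof.* **Step 1.** Solve $(r^{N-1}\langle u'\rangle)'=(V-\lambda_0)r^{N-1}\langle u\rangle$ with $u(1)=0$ and $u'(1)=1$. Take $V=0$ on each side of $1$ until the flux $r^{N-1}\langle u'\rangle$ falls to $1/2$. This happens within distance $O(\lambda_0^{-1/p})$. Take $V=\lambda_0$ on the rest of $[1/2,2]$. Then $u'\asymp1$.

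On functions $y(r)x_N/r$, the second variation is a positive multiple of
$$\int\Big[u'^{\,p-2}\Big((p-1)y'^2+\frac{N-1}{r^2}y^2\Big)+(p-1)(V-\lambda_0)|u|^{p-2}y^2\Big]r^{N-1}dr .$$
For a fixed cutoff $y$ equal to $1$ near $1$, the first term contributes $O(1)$. By the drop in flux, the second contributes at most $-c\lambda_0^{1/p}$. Fix $\lambda_0$ so large that the sum is negative and $\lambda_0$ exceeds the first eigenvalues of $\{1/8<r<1/4\}$ and $\{3<r<4\}$.

Shrinking $(1/2,2)$ towards $1$, we reach an interval $(r_-,r_+)$ on which this form, with Dirichlet conditions, has lowest eigenvalue $0$. Let $y>0$ be the null function. Put $\varphi_0=y(r)x_N/r$ and $A_*=\{r_-<r<r_+\}$. Choose $S\Subset A_*$ with $V=0$ near $\bar S$.

**Step 2.** Let $Q_*$ be $Q_0$ with $A_*$ in place of $A$. Let $Y\subset H^1(A_*)$ consist of the functions constant on each boundary sphere. Expand in spherical harmonics. The nonradial part of $\varphi\in Y$ vanishes on $\partial A_*$. On such functions $Q_*\ge0$, and by our symmetry convention the kernel is $\mathbb R\varphi_0$.

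On radial functions vanishing at $r=1\pm\kappa$, with $\kappa$ small, $Q_*$ is coercive. To see this, use Poincaré's inequality between the two spheres and (2) outside them. Coercivity survives when the two evaluations are replaced by nearby radial averages $\ell_0,\ell_1$. Let $g_2$ be a multiple of $x_Ng_0$, normalise, and choose $O$. For a small $c_0>0$,
$$Q_*(\varphi)\ge2c_0\|\varphi-\ell_2(\varphi)\varphi_0\|_{H^1(A_*)}^2\quad\text{on }Y\cap\ker\ell_0\cap\ker\ell_1.\tag{3}$$

**Step 3.** For large $j$, keep $V$ on $[r_--1/j,\,r_++1/j]$. On two adjacent, extremely thin intervals take $V$ so large that the flux rises to $j$. Beyond these take $V=0$. The flux stays comparable to $j$ out to the boundary of a fixed shell $A=\{r_--d<r<r_++d\}$, with $d<1/8$. By Sturm comparison $u$ later vanishes on both sides. Its first zeros define $\Omega_0$.

The zero extension of $y$ is not a solution across $r_+$. Adding a small bump there makes the form negative, which gives (M2).

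Put $\mu_j=u^2u'^{\,p-2}$. On each component of $A\setminus A_*$ we have
$$\int\frac{dr}{\mu_j}=\int u'^{\,1-p}\,\frac{du}{u^2}\to0,$$
and $\mu_j\to\infty$ uniformly on the half farther from $A_*$. So if the part of $Q_0(\varphi_j)$ over $A\setminus A_*$ is bounded, the traces of $\varphi_j$ on each sphere of $\partial A_*$ are within $o(1)$ of constants in $L^2$.

Suppose (M1) failed for a sequence $j\to\infty$, and normalise the offending functions in $L^2(A_*)$. Take $c_0$ below the ellipticity constant of $Q_*$. Then these functions are bounded in $H^1(A_*)$ and have bounded outer energy. A weak limit is a nonzero element of $Y$, and lower semicontinuity contradicts (3). ∎

By (M1) and the last term of $Q_0$,
$$Q_0(\varphi)>0\quad\text{whenever }\varphi\neq0\text{ and }\ell(\varphi)=0.\tag{4}$$

We will choose small constants $\rho,\varepsilon,\delta$, in this order. Put $Z=B(P,\rho)\Subset O$ and $G=Z\cup(A\setminus\bar S)$.

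We also fix a set $E$ and a probability measure $\nu\in H^{-1/2}(\mathbb R^{N-1})$, both carried by $\{|x'|\le\rho/4\}$.

- If $p>2$, let $E=\{0\}$ and let $\nu$ have a smooth density.
- If $p<2$, fix $d_0\in(N-2,N-p)$ and a large integer $n$. Start from a cube. Repeatedly divide each cube into $n^{N-1}$ equal cells, and keep in each cell the concentric cube whose side is $n^{-(N-1)/d_0}$ times that of the parent. Let $E$ be the limit set and $\nu$ its natural measure. Then $\nu\in H^{-1/2}$ because $d_0>N-2$.

In both cases, a lift of $E$ to a $1$-Lipschitz graph has zero $p$-capacity. It can also be covered by the interiors of finitely many balls with disjoint doubles and arbitrarily small total volume.

## 4. A reduction that is uniform in the holes

A *configuration* is a pair $(\Omega,V)$. Here $\Omega$ is $\Omega_0$ minus finitely many disjoint closed balls in $G$, called *holes*, and $V\ge0$ is bounded and compactly supported in $G$. On $X=W_0^{1,p}(\Omega)$ put
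$$R(w)=\frac{\int|\nabla w|^p+V|w|^p}{\int|w|^p},\qquad J_\lambda(w)=\int|\nabla w|^p+(V-\lambda)|w|^p.$$
Consider solutions $v\in X$ of
$$-\Delta_pv+(V-\lambda)\langle v\rangle=\sum_{i=0}^2s_ig_i,\qquad\lambda=R(v),\qquad\ell_0(v)=1.\tag{5}$$
Call $v$ *$\delta$-good*, or simply *good*, if the following hold.

- **(G1)** $\|v-u_0\|_p+|\lambda-\lambda_0|+|s|<\delta$.
- **(G2)** There is a finite family $\mathcal B$ of closed balls whose doubles $2B$ are disjoint subsets of $G$, and all holes lie in the interior of $F=\bigcup B$. There is $\tilde v\in C^1(\bar A)$, equal to $v$ on $A\setminus F$ and without zeros on the doubles, such that
$$\|\tilde v-u_0\|_{C^1(\bar A)}+\sum_B\int_{2B}|\tilde v|^{-m}<\delta,\qquad m=2N\max(p,p').$$
- **(G3)** $v$ has no zeros in $\Omega\setminus S$ or in $\Omega\cap F$.

The nodal set of a good solution is the $C^1$ hypersurface $\{\tilde v=0\}$. In $O$ it is a $1$-Lipschitz graph $x_N=\gamma(x')$.

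Given $z$ on $A\setminus F$, reflect it across each $\partial B$ and cut off its difference from its mean over $2B\setminus B$. This gives a linear extension $\hat z$ to $A$, with $\int_Ab(\hat z)\le C\int_{A\setminus F}b(z)$ and the same bound for gradients. For $w\in X$ put
$$D(w,v)=\int\beta(\nabla w,\nabla v)+(V-\lambda)\beta(w,v).$$
If $\ell(w)=\ell(v)$, or if $s=0$, then $D(w,v)=J_\lambda(w)$.

**Lemma 2.** *Fix the model. For small $\delta$, good $v$, $w\in X$ and $z=w-v$,*
$$\int_Ab(\nabla\hat z)\le C\,D(w,v)+C'\int_Ab(\hat z).\tag{6}$$
*Now let $v_n$ be $\delta_n$-good in arbitrary configurations, with $\delta_n\to0$. Suppose that $\eta_n\to0$ and that $\int_{A\setminus F_n}b(z_n)$ and $D(w_n,v_n)$ are at most $C\eta_n^2$. Then a subsequence of $\hat z_n/\eta_n$ converges weakly in $W^{1,\min(p,2)}(A)$ to some $\varphi\in H^1(A)$, and*
$$\eta_n^{-2}\int_{A\setminus F_n}b(z_n)\to\frac{p(p-1)}2\int_A\varphi^2,\qquad\frac p2Q_0(\varphi)\le\liminf\eta_n^{-2}D(w_n,v_n).$$

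*Proof.* Put $y=\beta(w,v)/\langle v\rangle$. Where $v\ne0$ and the $g_i$ vanish, Picone's identity [17] takes the form
$$\beta(\nabla w,\nabla v)+(V-\lambda)\beta(w,v)=\beta(\nabla w,\tfrac wv\nabla v)+\operatorname{div}(y\langle\nabla v\rangle).$$
Integrate it over $\Omega'=(\Omega\setminus S)\cup(\Omega\cap F)$. No term arises from $\partial\Omega$: take $w\in C_c^\infty(\Omega)$ first, then use Fatou's lemma. Hence
$$\begin{aligned}D\ge{}&\int_{S\setminus F}\big[\beta(\nabla w,\nabla v)-\lambda\beta(w,v)\big]+\int_{\Omega'}\beta(\nabla w,\tfrac wv\nabla v)\\&-\int_{\partial S}y\langle\nabla v\rangle\cdot\mathbf n+\sum_{B\subset S}\int_{\partial B}y\langle\nabla v\rangle\cdot\mathbf n.\end{aligned}\tag{7}$$

*The ball terms.* Suppose $v>0$ in $\Omega\cap B$; the other sign is the same. The zero extension of $v$ satisfies $-\Delta_pv\le C$ in $2B$, so $\int_{\partial B}\langle\nabla v\rangle\cdot\mathbf n\ge-C|B|$. Split $y\ge0$ into its mean over $2B\setminus B$ and the remainder. The trace–Poincaré inequality bounds the term for $B$ below by $-C\int_{2B\setminus B}(|y|+|\nabla y|)$. On this annulus, with $k=\max(p,2)$,
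$$|y|+|\nabla y|\le C|v|^{-k}b(z)+C|v|^{1-k}b'(|z|)|\nabla z|.$$
By (1), (G2) and the embedding $W^{1,1}\subset L^{N/(N-1)}$, the sum in (7) is at least
$$-\kappa\int_Ab(\nabla\hat z)-C_\kappa\delta^{1/N}\|b(\hat z)\|_{W^{1,1}(A)}\qquad\text{for every }\kappa>0.\tag{8}$$

*Proof of (6).* On $A\setminus F$ we have $\beta(\nabla w,\nabla v)\asymp b(\nabla z)$. On $A\setminus(S\cup F)$,
$$\beta(\nabla w,\nabla v)\le C\beta(\nabla w,\tfrac wv\nabla v)+Cb(z).$$
Also $\beta(w,v)\le C(1+|v|^{p-2})b(z)$. Since $\partial_r\tilde v\ge c$, integration along rays bounds the $\lambda$-term and the $\partial S$-term in (7) by $C\|b(\hat z)\|_{W^{1,1}}$. Finally, (1) gives
$$|\nabla b(\hat z)|\le\kappa\, b(\nabla\hat z)+C_\kappa b(\hat z).\tag{9}$$
Absorbing the gradient terms proves (6).

*The limit.* By (6) we can extract a weak limit $\varphi$, with convergence almost everywhere. The functions $Y_n=\eta_n^{-2}b(\hat z_n)$ are bounded in $W^{1,1}$. By (9) their gradients are equi-integrable. So $Y_n\to\frac{p(p-1)}2\varphi^2$ in $L^1(A)$ and in $L^1(\partial S)$.

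After division by $\eta_n^2$, the shell $|r-1|<\kappa$ contributes $O(\kappa^{\min(1,p-1)})$ to the $\lambda$-term. Thus the $\lambda$-term and the $\partial S$-term converge to the corresponding terms of $\frac p2Q_0(\varphi)$. By (8), the ball terms have nonnegative lower limit.

Restrict the nonnegative gradient terms to the part of $A\setminus F_n$ where $|z_n|+|\nabla z_n|\le\eta_n^{1/2}$. Its complement in $A$ has measure tending to $0$. On this set Taylor's expansion is uniform, and $\nabla z_n/\eta_n$, multiplied by its indicator, converges weakly in $L^2$ to $\nabla\varphi$. Lower semicontinuity finishes the proof. ∎

Let $e=\min(v,0)+\zeta$, where $\zeta\le0$ is a fixed small smooth bump at $-P$, supported away from the $g_i$. Then $\ell(e)=(0,\ell_1(v),0)$.

**Lemma 3.** *There is a closed $L^p$-ball $\mathcal U$ about $u_0$ such that, for small $\delta$ and good $v$:*

*(a) $v$ is the unique minimiser of $R$ on $\{w\in X\cap\mathcal U:\ell(w)=\ell(v)\}$.*

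*(b) If $s_1=0$, then $J_\lambda(v+\tau e)\le-c\tau^2$ for $|\tau|\le1/2$, with $c>0$ independent of $\rho$ and $\varepsilon$.*

*Proof.* (a) Otherwise there are $\delta_n\to0$ and $w_n\ne v_n$ with $\|z_n\|_p\to0$, $\ell(z_n)=0$ and $D(w_n,v_n)\le0$. If $z_n=0$ on $A\setminus F_n$, then (7) makes $w_n/v_n$ locally constant on $\Omega'$, so $w_n=v_n$. Hence we may take $\eta_n^2=\int_{A\setminus F_n}b(z_n)>0$. Lemma 2 then contradicts (4).

(b) Testing (5) with $v^-$ gives $J_\lambda(v^-)=0$, and hence $J_\lambda(v^+)=0$. So $J_\lambda(v^+-(1+\tau)v^-)=0$. Expanding about this function gives
$$J_\lambda(v+\tau e)=p\tau\big((1+\tau)^{p-1}-1\big)\int_{\{v=0\}}|\nabla v|^{p-1}\zeta+O(\tau^2\|\zeta\|_{C^1}^2).$$
Take the amplitude of $\zeta$ small. ∎

Call $t\in\mathbb R$ *good* if there is a good solution $v_t$ with $s_1=0$ and $\ell_2(v_t)=t$. For small $\delta$ this solution is unique. Indeed, by Lemma 3, two distinct ones would each have smaller quotient than the other.

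Put $\lambda(t)=R(v_t)$ and $h(t)=s_2$. Testing (5) with $v_t$ gives $s_0=-t\,h(t)$. Therefore **$v_t$ is an eigenfunction exactly when $h(t)=0$.**

**Lemma 4 (persistence).** *Let $t$ be good for $(\Omega,V)$. Let the energies of $(\Omega_n,V_n)$ $\Gamma$-converge in $L^p$ to that of $(\Omega,V)$. Assume that, outside a fixed compact subset of $\operatorname{int}F$, we have $\Omega_n=\Omega$ and $V_n$ uniformly bounded.*

*If $t_n\to t$, then for large $n$ the parameter $t_n$ is good for $(\Omega_n,V_n)$, with the same family $\mathcal B$. The values of $\lambda$ and $h$ converge, and the solutions converge in $L^p$ and in $C^1(\bar A\setminus\operatorname{int}F)$. If $\Omega_n=\Omega$ and $V_n$ is uniformly bounded, they converge in $C^1(\bar\Omega)$.*

*In particular, the good parameters form an open set, $h$ is continuous, and*
$$\lambda'(t)=p\,h(t)/\|v_t\|_p^p.\tag{10}$$

*Proof.* Let $\Lambda_n(q,t)$ be the minimum of $R_n$ over $w\in\mathcal U$ with $\ell(w)=(1,q,t)$. Put $q_0=\ell_1(v_t)$. Fix $\zeta_j\in C_c^\infty(S\setminus\bar O)$ with $\ell_i(\zeta_j)=\delta_{ij}$, and use them to correct the constraints of recovery sequences.

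If $(q_n,t_n)\to(q_0,t)$, then $\Gamma$-convergence and Lemma 3(a) show that the minimisers $v_n$ converge to $v_t$ in $L^p$, with converging quotients. So they are interior to $\mathcal U$ and solve (5). Testing with the $\zeta_j$ bounds the multipliers. Then (T1) gives the $C^1$ convergence, and the multipliers converge. This proves (G1).

For (G2), take $\tilde v_n=\tilde v_t+\chi(v_n-v_t)$. Here $\chi=1$ off $F$, and $\chi=0$ near the holes and the exceptional compact set.

For (G3), note that $v_n$ has the correct sign on $\partial S$ and on each $\partial B$. A wrong-sign part $w$ of $v_n$ in $\Omega_n\setminus S$ or in $B$ satisfies $\int|\nabla w|^p\le C\int|w|^p$. It lives on a set whose measure tends to $0$, so it vanishes by Poincaré's inequality. The strong maximum principle gives (G3).

Thus, for large $n$ and parameters in a fixed small box about $(q_0,t)$, all minimisers are good, hence unique. Comparison with $v_n+\kappa\zeta_j$ shows that $\Lambda_n$ is $C^1$ there, with gradient $p(s_1,s_2)/\|v_n\|_p^p$. By Lemma 3(b), for each small $\kappa>0$ we eventually have $\Lambda_n(q_0\pm\kappa,t_n)<\Lambda_n(q_0,t_n)$. An interior maximum in $q$ has $s_1=0$. ∎

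Below, each interval of good parameters comes with one family $\mathcal B$. A *small change* means that the parameters remain good, while $\lambda$, $h$ and $v_t$ change uniformly by as little as we wish. The change in $v_t$ is measured in $C^1$ outside the possibly enlarged set $F$.

A compact subset of $\Omega\cap G$ is *free* for $t$ if it contains no zero of $v_t$ and misses every annulus $2B\setminus\operatorname{int}B$. Freeness survives small changes and small displacements of the set, provided the new holes and doubles avoid it.

**Lemma 5.** *Let $T$ be a finite union of compact intervals of good parameters.*

*(a) (Conversion.) Let $V=V'+V''$ with $V',V''\ge0$ and $\operatorname{supp}V'$ free for $T$. Then $V'$ can be replaced by holes, with a small change on $T$. The new holes and new doubles lie in any prescribed neighbourhood of $\operatorname{supp}V'$. The same holes work for a compact set of pairs $(t,V'')$, with $V''$ uniformly bounded and carrying the weak-star topology.*

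*(b) (Shielding.) Let $E'$ be a lift of $E$ that is free for $T$, and let $U$ be a neighbourhood of $E'$. One can enlarge the families by balls with doubles in $U$, and find a neighbourhood $U'\subset U$ of $E'$ inside every $\operatorname{int}F$, so that adding any holes and any potential in $U'$ causes only a small change on $T$.*

*Proof.* (a) Take a grid of mesh $l$. In each cell, spread the mass of $V'$ evenly over the concentric cube of side $\theta l$. For fixed $\theta$ these potentials are bounded and converge weak-star to $V'$ as $l\to0$, so Lemma 4 applies.

For small $l$, each cube carrying mass lies either in $\operatorname{int}F$ or away from all doubles. In the second case, add to $\mathcal B$ the concentric ball of radius $\sqrt N\theta l$. For small $\theta$ the new doubles are disjoint and have total volume $O(\theta^N)$. On them $|v_t|$ is bounded below independently of $\theta$. So (G2) and (G3) persist.

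Now all the cubes lie in $\operatorname{int}F$. Perforate them by (T3) and apply Lemma 4 again. Uniformity follows from compactness, since Lemma 4 allows arbitrary convergent sequences.

(b) Cover the part of $E'$ outside $F$ by balls with disjoint doubles of very small total volume, and add them to $\mathcal B$. Since $E'$ has zero capacity, functions vanishing near $E'$ are dense in $X$. So any additions in neighbourhoods shrinking to $E'$ give energies that $\Gamma$-converge to the original one. Apply Lemma 4. ∎

## 5. Linearisation

In this section $u=v_t$ is a good eigenfunction, $\Gamma$ is its nodal set, and $\operatorname{supp}V\cap F=\emptyset$. By Hopf's lemma the critical set of $u$ is compact in $\Omega$. Near it, $u\ne0$ and $V=0$.

Following Takáč [15], let $\mathcal H$ be the completion of the set of $\varphi\in X$ with finite norm
$$\|\varphi\|_{\mathcal H}^2=\int|\nabla u|^{p-2}|\nabla\varphi|^2+\varphi^2 ,$$
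with the convention $\infty\cdot0=0$. Put
$$Q(\varphi)=\int M(\nabla u)\nabla\varphi\cdot\nabla\varphi+(p-1)(V-\lambda)|u|^{p-2}\varphi^2 .$$
The equation for $u$ gives $Q(u,\cdot)=0$.

The zero-order part of $Q$ is compact on $\mathcal H$. For $p<2$ this holds because $\mathcal H\subset H^1_0$ and $|u|\asymp\operatorname{dist}(\cdot,\Gamma\cup\partial\Omega)$. For $p>2$, test the equation with $\chi\varphi^2\operatorname{sign}u$, where $\chi$ is a cutoff around the critical set. This gives
$$\|\varphi\|_2^2\le C\|\varphi\|_{\mathcal H}\,\big\||\nabla u|^{p/2}\varphi\big\|_2 ,$$
and compactness follows from Rellich's theorem away from the critical set.

For $p>2$ we also have $|\nabla u|^{2-p}\in L^1$, so that $\mathcal H\subset W^{1,1}_0$. This is an estimate of Damascelli and Sciunzi [9]. It follows from the classical fact $|\nabla u|^{p/2}\in H^1_{\rm loc}$ on testing with $\chi^2(|\nabla u|^p+\kappa)^{(2-p)/p}\operatorname{sign}u$ and letting $\kappa\to0$.

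For $\varphi\in X\cap\mathcal H$, dominated convergence gives $\eta^{-2}J_\lambda(u+\eta\varphi)\to\frac p2Q(\varphi)$ as $\eta\to0$. So $Q(e)\le-c$ by Lemma 3(b). Letting $\eta\to0$ in (6), taking $\eta_n$ small enough in Lemma 2, and using density, we obtain:

**(L)** *Let $\delta_n\to0$, and let $\|\varphi_n\|_{L^2(A\setminus F_n)}$ and $Q_n(\varphi_n)$ be bounded above. Then $\hat\varphi_n$ is bounded in $H^1(A)$. If $\hat\varphi_n\rightharpoonup\varphi$, then $Q_0(\varphi)\le\liminf Q_n(\varphi_n)$.*

If $\ell(\varphi_n)$ is bounded, the $L^2$ bound is automatic. Otherwise normalising would contradict (4).

In the same way, for small $\delta$ we have $Q>0$ on $\mathcal H_0\setminus\{0\}$, where $\mathcal H_0=\ker\ell$. Functions vanishing on $A\setminus F$ are handled by (2), as in Lemma 3(a). By compactness of the zero-order part, $Q$ is coercive on $\mathcal H_0$.

A *weight* is a bounded function $\omega(x')\ge0$ supported in $|x'|\le\rho/2$. Write $\int\omega\varphi=\int\omega(x')\varphi(x',\gamma(x'))\,dx'$ and $Q_\omega(\varphi)=Q(\varphi)+\int\omega\varphi^2$. Since $e=0$ on $\Gamma\cap O$, we have $Q_\omega(e)<0$. Hence
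$$a(\omega)=\max_q\ \min_{\ell(\varphi)=(0,q,1)}Q_\omega(\varphi)$$
has a unique saddle point $\psi_\omega$. Since $Q_\omega(u,\cdot)=0$, it satisfies
$$Q_\omega(\psi_\omega,\cdot)=a(\omega)(\ell_2-t\ell_0),\qquad a(\omega)-a(\omega')=\int(\omega-\omega')\psi_\omega\psi_{\omega'}.\tag{11}$$
Write $a=a(0)$. Integration by parts gives $Q(\varphi,\min(u,0))=(p-1)\int_\Gamma|\nabla u|^{p-1}\varphi$. In the model, therefore, $Q(\varphi_1,e)=0$, and so **the model has $a\le Q_0(\varphi_1)<0$.**

**Lemma 6.** *One can fix $\rho,\varepsilon,\delta$ so that the following hold for every such $u$.*

*(a) For every weight, $\psi_\omega>0$ in $O\setminus F$. Moreover $\psi_\omega\ge c$ near $\partial O$ and $\|\psi_\omega\|_{L^2(A\setminus F)}\le C$, uniformly.*

*(b) If $\omega$ is a mollification of $\nu$ of radius at most $\rho/4$, then $a(\kappa\omega)>0$ for large $\kappa$.*

*Proof.* Consider arbitrary sequences with $\delta_n\to0$.

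(a) Points have zero $2$-capacity. So we can cut $\varphi_1$ off to vanish on $Z$, with a change in $H^1(O)$ that tends to $0$ with $\rho$. Outside $S$, replace $\varphi_1$ by $u_n$ times a uniformly Lipschitz function that is constant on each ball of $\mathcal B_n$ and equals $\varphi_1/u_0$ off the doubles. Join the two definitions by a cutoff near $\partial S$. The resulting $\xi_n\in\mathcal H_n$ vanish on $Z$ and satisfy
$$\ell(\xi_n)=(0,0,1),\qquad Q_n(\xi_n)\le\kappa_\rho,\qquad|Q_n(\xi_n,e_n)|\le\kappa_\rho$$
for large $n$. Here $\kappa_\rho\to0$ as $\rho\to0$, independently of $\varepsilon$. Hence $a(\omega_n)\le\max_qQ_n(\xi_n+qe_n)\le C\kappa_\rho$.

Write $\psi_{\omega_n}=\varphi_n+q_ne_n$ with $\ell(\varphi_n)=(0,0,1)$. Since $Q_{\omega_n}(\psi_{\omega_n},e_n)=0$, we get $Q_n(\varphi_n)+cq_n^2\le C\kappa_\rho$. By (L), the $\hat\psi_{\omega_n}$ are bounded in $H^1(A)$. By (M1), every weak limit is within $C(\kappa_\rho+\varepsilon)^{1/2}$ of $\varphi_0$ in $H^1(S)$, with $C$ independent of $\rho$ and $\varepsilon$.

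Near $\partial O$ these functions solve homogeneous linear equations with converging coefficients. For small $\rho$ and $\varepsilon$, (T2) therefore gives $\psi_{\omega_n}\ge c$ there. The negative part of $\psi_{\omega_n}$ in $O$ then belongs to $\mathcal H_0$ and has zero $Q_{\omega_n}$-energy, so it vanishes. Harnack's inequality gives strict positivity.

(b) Otherwise there are mollifications $\omega_n$ and functions $\varphi_n$ with $\ell(\varphi_n)=(0,0,1)$ and $Q_n(\varphi_n)+n\int\omega_n\varphi_n^2\le0$. By (L) and (M1), a weak limit $\varphi$ satisfies $\|\varphi-\varphi_0\|_{H^1(S)}^2\le\varepsilon/c_0$, and $\int\omega_n\varphi_n\to0$.

The traces on the graphs converge weakly in $H^{1/2}$. A subsequence of $\omega_n$ converges strongly in $H^{-1/2}$ to a probability measure $\nu'$ with $\|\nu'\|_{H^{-1/2}}\le\|\nu\|_{H^{-1/2}}$. Hence $\int\varphi\,d\nu'=0$, and
$$\min_{\bar O}\varphi_0\le\int(\varphi_0-\varphi)\,d\nu'\le C\|\nu\|_{H^{-1/2}}\sqrt\varepsilon .$$
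This is false when $\varepsilon$ is small in terms of $\rho$. ∎

The constants $\rho,\varepsilon,\delta$ are now fixed. For fixed $\Omega$ and $\mathcal B$, and uniformly bounded $V$ and $\omega$, Lemma 6(a) and (T2) give
$$C^{-1}\le\psi_\omega\le C\quad\text{on each compact subset of }O\setminus F,\tag{12}$$
uniformly in $u$. By (11), $\kappa\mapsto a(\kappa\omega)$ is continuous, and it is strictly increasing if $\omega\ne0$.

**Lemma 7.** *Let $\eta_n\downarrow0$, $\lambda_n\to\lambda$, and $v_n\to u$ in $C^1(\bar\Omega)$, where $v_n\in X$ and*
$$-\Delta_pv_n+(V-\lambda_n)\langle v_n\rangle=\sum s_{i,n}g_i-\eta_nf_n .$$
*Assume $\ell(v_n-u)=O(\eta_n)$ and $\sum s_{i,n}\ell_i(v_n)=o(\eta_n)$. Assume the $f_n$ are supported in a fixed compact subset of $Z\setminus F$, with $\sup_{x'}\int|f_n|\,dx_N$ bounded.*

*Along a subsequence, $(v_n-u)/\eta_n\to\varphi\in\mathcal H$ in $L^2$ and locally uniformly in $O\setminus F$. Also $(\lambda_n-\lambda)/\eta_n\to\dot\lambda$, $s_n/\eta_n\to\sigma$ and $f_n\rightharpoonup f$, with*
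$$Q(\varphi,\xi)+f(\xi)=\dot\lambda\int\langle u\rangle\xi+\sum\sigma_i\ell_i(\xi)\quad(\xi\in\mathcal H),\qquad\dot\lambda\int|u|^p=f(u).\tag{13}$$

*Proof.* The difference quotients $\varphi_n$ solve linear equations with matrices $M_n=\int_0^1M(\nabla u+\tau\nabla(v_n-u))\,d\tau$.

- For $p<2$ we have $c\le M_n\le C|\nabla u|^{p-2}$, and the zero-order coefficient is $O(|u|^{p-2})$.
- For $p>2$ we have $c|\nabla u|^{p-2}\le M_n\le C$, and the zero-order coefficient is bounded.

Put $L_n^2=\int(M_n\nabla\varphi_n\cdot\nabla\varphi_n+\varphi_n^2)+\eta_n^{-2}|\lambda_n-\lambda|^2$. Testing with the $\zeta_j$ gives $|s_n|/\eta_n\le CL_n$.

Suppose $L_n$ is bounded. A subsequence has a limit $\varphi\in\mathcal H$, and the zero-order terms converge by the compactness shown above. For $\xi\in X\cap\mathcal H$, the principal term converges on $\{|\nabla u|>\kappa\}$. On the complement it is at most
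$$L_n\Big(\int_{|\nabla u|\le\kappa}M_n\nabla\xi\cdot\nabla\xi\Big)^{1/2},$$
which tends to $0$ as $n\to\infty$ and then $\kappa\to0$. This proves the first equation. Taking $\xi=u$ gives the second, since $\sum\sigma_i\ell_i(u)=0$. Uniform convergence follows from (T2).

If $L_n\to\infty$, apply the same argument to $\varphi_n/L_n$. The limit has $f=0$, $\dot\lambda=0$ and $\varphi\in\mathcal H_0$, so $\varphi=0$. Testing the equation for $\varphi_n/L_n$ with itself then gives $1=o(1)$, a contradiction. ∎

Let $W\ge0$ be bounded and compactly supported in $Z\setminus F$. Let $h(y,t)$ be the reduced function for $V+yW$, $y\ge0$. Take $\xi=\psi_0$ in (13) and use (11). This shows that $h$ is differentiable at each of its zeros, with
$$\partial_th=a,\qquad\partial_yh=\int W\langle u\rangle\psi_0-\frac{\int W|u|^p}{\int|u|^p}\int\langle u\rangle\psi_0.\tag{14}$$
Here $u$, $a$ and $\psi_0$ belong to the zero in question.

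**Lemma 8.** *Suppose $h(t)=0$ and $h<0$ just to the right of $t$, so that $a\le0$. Suppose $a=0$, and let $U$ be an open set meeting $\Gamma\cap Z$. Then there are $W\ge0$ compactly supported in $U\setminus\Gamma$, and $y_n\downarrow0$, $t_n\to t$, such that $h(y_n,t_n)=0$. The corresponding slopes satisfy $a_n<0$ and $a_n\to0$.*

*Proof.* We may assume $U\Subset Z\setminus F$. We first show that $\int\langle u\rangle\psi_0$ is bounded uniformly over the zeros near $(0,t)$, as long as $yW\le1$.

By Lemma 6(a) and (T2), $|\psi_0|\le C|u|$ near $\partial S$ and near the spheres $\partial(\frac32B)$. Restrict $(\pm\psi_0-C|u|)^+$ to $(\Omega\setminus S)\cup\bigcup\frac32B$. There $|u|$ solves the linearised equation. So this restriction lies in $\mathcal H_0$, has zero energy, and vanishes. Together with the $L^2$ bound in Lemma 6(a), this proves the claim.

Choose $W\ne0$ supported in $U\cap\{0<u<\kappa\}$, with $\kappa$ small. By (12) and (14), $\partial_yh$ lies between two positive constants at all zeros near $(0,t)$.

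A continuous function with positive derivative at every zero has at most one zero. So for $t'\ge t$ close to $t$ there is a unique small $y(t')$ with $h(y(t'),t')=0$. It satisfies $y(t)=0$ and $y(t')>0$ for $t'>t$. By uniqueness $y$ is continuous. It is therefore differentiable, with $y'=-\partial_th/\partial_yh$. In particular $y'(t)=0$. The mean value theorem gives $t_n\to t$ with $0<y'(t_n)\to0$. ∎

## 6. Splitting an eigenfunction

Let $u=v_{t_0}$ be as in Section 5, with $a<0$. Suppose a continuous weight $\omega$ has $a(\omega)>0$. Scale it so that $a(\omega)=0$. Put $\omega_*=\omega\psi_\omega^{2-p}$ and
$$\mathcal F(\varphi)=\tfrac12Q(\varphi)+\tfrac1p\int\omega_*|\varphi|^p,\qquad\Phi(q,\tau)=\min_{\ell(\varphi)=(0,q,\tau)}\mathcal F(\varphi),\qquad f(\tau)=\max_q\Phi(q,\tau).$$

The minimisers are unique by strict convexity. Their positive and negative parts are subsolutions of the linearised equation in $O\setminus F$. By (T2) they are locally bounded there, and they depend continuously on $(q,\tau)$, locally uniformly in $O\setminus F$.

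The function $\Phi$ is $C^1$. Comparison along $e$ shows that it is uniformly concave in $q$. So $\mathcal F$ has exactly one critical point $\varphi^\tau$ on $\{\ell_0=0,\ \ell_2=\tau\}$, and $f$ is even and $C^1$. We have $\varphi^0=0$. By (11) we also have the twin solutions
$$\varphi^{\pm1}=\pm\psi_\omega,\qquad f'(\pm1)=0.$$

With $K_*=\int\omega\psi_\omega^2>0$,
$$f(\tau)\le\max_q\mathcal F(\tau\psi_\omega+qe)=K_*\big(|\tau|^p/p-\tau^2/2\big),$$
with equality at $\tau=0,\pm1$. The two ranges of $p$ now behave differently.

**(F1)** *If $p<2$, then $f$ attains its maximum exactly at $\pm1$.* This is immediate from the last inequality.

**(F2)** *If $p>2$, then $f\ge f(\pm1)$, $f(\pm1)<f(0)$, and $f'$ is unbounded above on $[1,\infty)$. For $\tau\ne0$, $\varphi^\tau$ has the sign of $\tau$ in $O\setminus F$.*

To see (F2), use convexity in $\varphi^2$. For $L>0$,
$$\tfrac1p|\varphi|^p\ge\tfrac12(L\psi_\omega)^{p-2}\varphi^2+\big(\tfrac1p-\tfrac12\big)(L\psi_\omega)^p .$$
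Hence $f(\tau)\ge\frac12a(L^{p-2}\omega)\tau^2+L^pf(1)$. Use this with $L=1$ and with $L=2$. The sign statement follows from Lemma 6(a), because $\varphi^\tau=\tau\psi_{\omega'}$ with $\omega'=\omega_*|\varphi^\tau|^{p-2}$.

For $c\in\mathbb R$, small $\eta>0$ and $\theta=\eta/|\log\eta|$, define a layer potential near $\Gamma\cap Z$ by
$$V_{\eta,c}(x)=\eta^{2-p}\theta^{-1}\omega_*(x')\,\mathbf 1\Big\{0<x_N-\gamma(x')+\eta c\,\frac{\psi_0}{\partial_Nu}(x',\gamma(x'))<\theta\Big\}.$$
On this layer $u=-\eta c\psi_0+o(\eta)$.

**Lemma 9.** *Let $(c,\tau)$ range over a compact set. For small $\eta$, the parameter $t=t_0+\eta(c+\tau)$ is good for $(\Omega,V+V_{\eta,c})$, with the same family $\mathcal B$. As $\eta\to0$, uniformly in $(c,\tau)$:*

- *$h(t)/\eta\to ac+f'(\tau)$;*
- *$v_t\to u$ in $C^1(\bar\Omega)$;*
- *$(v_t-u)/\eta\to c\psi_0+\varphi^\tau$ locally uniformly in $O\setminus F$.*

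*In particular $v_t/\eta=\varphi^\tau+o(1)$ on the layer, and by (10)*
$$\lambda(t)=\lambda(t_0+\eta c)+p\eta^2\|u\|_p^{-p}\big(f(\tau)+ac\tau+o(1)\big).\tag{15}$$

*Proof.* Let $q$ range over a compact interval whose interior contains all the maximisers of $\Phi(\cdot,\tau)$. Choose $L$ larger than the supremum, over the lift of $\operatorname{supp}\omega$, of the moduli of the corresponding minimisers of $\mathcal F$.

In the layer term of $R$, replace $|w|^p$ by its affine $C^1$ continuation for $|w|>L\eta$. Minimise this quotient in $\mathcal U$ subject to
$$\ell(w-u)=\eta\big(c\,\ell(\psi_0)+(0,q,\tau)\big).$$
The competitor obtained by correcting $u$ with the $\zeta_j$ has layer energy $O(\eta^2)$. By Lemma 3(a), the minimisers $v$ converge to $u$ in $L^p$.

The layer force is $O(|\log\eta|)$ on a set of measure $O(\theta)$, so it is bounded in every $L^k$ with $k<\infty$. By (T1), $v\to u$ in $C^1(\bar\Omega)$. Testing with $v$ gives $\sum s_i\ell_i(v)=O(\eta\sup_{\rm layer}|v|)=o(\eta)$.

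So Lemma 7 applies. The limiting force is carried by $\Gamma$, so $\dot\lambda=0$. Write the limit of $(v-u)/\eta$ as $c\psi_0+\varphi$, and let $T_L$ denote truncation at $\pm L$. By (11) and (13),
$$Q(\varphi,\xi)+\int\omega_*\langle T_L\varphi\rangle\xi=\sum\sigma_i\ell_i(\xi)-ac\,(\ell_2-t_0\ell_0)(\xi),\qquad\ell(\varphi)=(0,q,\tau).$$
By monotonicity and coercivity on $\mathcal H_0$, this problem has only one solution. By the choice of $L$, the minimiser of $\mathcal F$ is a solution. Hence $\varphi$ is that minimiser, $\sigma_1=\partial_q\Phi$, and $\sigma_2=ac+\partial_\tau\Phi$.

For small $\eta$ we therefore have $|v|<L\eta$ on the layer, so $v$ solves the untruncated equation (5). It is good, as in Lemma 4. Hence it is unique and continuous in $q$. Since $\partial_q\Phi$ changes sign at its unique zero, $s_1$ vanishes at a nearby value of $q$. This gives $v_t$. ∎

## 7. Proof of the Theorem

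For a good $t$, let $E_t$ be the lift of $E$ to the nodal graph of $v_t$ in $O$.

### The iteration for $p<2$

We maintain a configuration $(\Omega,0)$ and finitely many compact intervals of good parameters, such that:

1. On each interval, $h>0$ at the left endpoint and $h<0$ at the right endpoint.
2. If $t$ and $t'$ lie in different intervals, then $E_t$ is free for $t'$.
3. The images of the intervals under $\lambda$ are disjoint.

By property 1, $h$ has degree $-1$ on each interval $I$, so $\lambda(I)$ contains an eigenvalue.

The model has $h(0)=0$ and $h'(0)=a<0$. Take a small interval about $0$ and convert $V_0$ by Lemma 5(a). This starts the construction.

We now replace one interval $I$ by two. Let $t_1$ be the largest zero of $h$ in $I$. Choose a small neighbourhood $U$ of $E_{t_1}$ whose closure misses the doubles belonging to $I$ and the nodal sets belonging to the other intervals. Its capacity can be arbitrarily small. Shield the other intervals by Lemma 5(b). All further modifications will lie in the resulting set $U'$.

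By Lemma 8, after adding a small potential $yW$ if necessary, we have an eigenfunction $u$ close to $v_{t_1}$ with $a<0$. By Lemma 6(b), Section 6 applies with a weight whose lifted support lies in $U'$.

Choose small intervals about $\pm1$ on which $\pm\varphi^\tau>0$ on $\Gamma\cap\bar Z$. By (F1), for small $c>0$ the function $f(\tau)+ac\tau$ has an interior maximum on each of them, and it is below $f(1)$ at their endpoints. The maximum near $1$ is below $f(1)$, and the maximum near $-1$ is above $f(1)$.

By the mean value theorem there are subintervals $J_\pm$ on which $f(\tau)+ac\tau$ has disjoint ranges, with $ac+f'$ positive at each left endpoint and negative at each right endpoint. For small $\eta$, Lemma 9 turns these into intervals $I_\pm$ satisfying properties 1 and 3.

For $t\in I_+$ and $t'\in I_-$, Lemma 9 also gives $v_t>v_{t'}$ on $E_t\cup E_{t'}$. So property 2 holds for this pair. For the other pairs it follows from shielding and the smallness of the changes.

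The support of $yW+V_{\eta,c}$ is free for $I_\pm$. Indeed, $u\ne0$ on $\operatorname{supp}W$, and $v_t/\eta$ is close to $\varphi^\tau\neq0$ on the layer. Convert this potential by Lemma 5(a), inside $U'$ and away from the nodal sets belonging to $I_\pm$. Properties 1–3 persist, and the potential is again zero. The sets $\lambda(I_\pm)$ are as close to the former value $\lambda(t_1)$ as we wish.

Split all intervals of one generation in turn. Generation $k$ has a domain $\Omega_k$ and $2^k$ intervals. Enclose their $\lambda$-images in the interiors of disjoint compact intervals of length at most $2^{-k}$, which we call *windows*. By making the later changes small, we ensure that each window lies inside its parent's window.

We can also choose open sets $U_k$ containing all the sets $E_t$ of generation $k$, with $\bar U_k\subset\Omega_k\cap U_{k-1}$ and $\operatorname{cap}_p\bar U_k\le2^{-k}$. All later holes are placed in $U_k$.

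The nested windows define a Cantor set. Each of its points is a limit of eigenvalues of $(\Omega_k,0)$.

### The iteration for $p>2$

After step $k$ we have a configuration $(\Omega_k,V_k)$, intervals $I_1,\dots,I_k$ of good parameters, compact windows $L_1<\dots<L_k$, and a good parameter $t_k$, such that:

1. On $I_j$, $h<0$ at the left endpoint and $h>0$ at the right endpoint. Also $\min_{I_j}\lambda\in\operatorname{int}L_j$.
2. $h(t_k)=0$, $h\le0$ near $t_k$, and $h<0$ just to the right of $t_k$. Also $\lambda(t_k)>\max L_k$.
3. The point $E_{t_k}$ is free for every $I_j$. The set $\operatorname{supp}V_k$ is free for $t_k$ and for every $I_j$, and it misses the set $F$ belonging to $t_k$.

By property 1 and (10), each $L_j$ contains an eigenvalue.

Choose a ball $U_k$ about $E_{t_k}$, of radius at most $2^{-k}$, with closure in $\Omega_k\cap U_{k-1}$. Require its closure to miss $\operatorname{supp}V_k$ and the doubles belonging to $t_k$. Shield $I_1,\dots,I_k$, obtaining $U'\subset U_k$. Fix a continuous weight $\omega\ne0$ whose lifted support lies in $U'$.

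By property 2, $a=0$ at $t_k$. Lemma 8 gives nearby eigenfunctions of $(\Omega_k,V_k+yW)$, with $\operatorname{supp}W\subset U'$, for which $a$ is negative and arbitrarily close to $0$. By (11) and (12), one of them has $a(\omega)>0$. So Section 6 applies. For the first step, use instead the model itself and Lemma 6(b), with $U_0=Z$ and $W=0$.

By (F2), $\mu=\max_{[-1,0]}f'$ is positive. Since $f'(0)=0$, we can choose $J=[-1,-\kappa]$ containing a maximum point and with $f'(-\kappa)<\mu/2$. Choose $J'=[1,\tau_1]$ with $f'(\tau_1)>2\mu$. Let $c$ vary so that $ac\in[-2\mu,-\mu/2]$. Then:

- $ac+f'$ is negative at both endpoints of $J$.
- $\max_J(ac+f')$ has opposite signs at the two extreme values of $c$.
- $ac+f'$ is negative at the left endpoint of $J'$ and positive at the right endpoint.
- $\min_{J'}(f+ac\tau)\le f(1)-\mu/2$, while $\min_J(f+ac\tau)\ge f(1)$.

For small $\eta$, Lemma 9 transfers these signs to $h$ and this gap to $\lambda$, uniformly in $c$. By the sign statement in (F2), the support of $V_{\eta,c}$ is free for the parameters coming from $J\cup J'$. For the same reason, $E_t$ is free for $t'$ whenever $t$ comes from $J$ and $t'$ from $J'$.

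Now convert $V_k+yW$ by Lemma 5(a), simultaneously for all $c$, placing the holes away from the layers and the new nodal sets. This defines $\Omega_{k+1}$, and all the strict inequalities persist.

By the intermediate value theorem, choose $c$ so that the maximum of $h$ on the interval corresponding to $J$ is exactly $0$. Put $V_{k+1}=V_{\eta,c}$. Let $t_{k+1}$ be the largest zero of $h$ in that interval, and let $I_{k+1}$ correspond to $J'$. Then
$$\max L_k<\min_{I_{k+1}}\lambda<\lambda(t_{k+1}),$$
so we can choose $L_{k+1}$. Properties 1–3 hold again.

Thus every window $L_j$ contains an eigenvalue of $(\Omega_k,V_k)$ for all $k\ge j$.

### The limit domain

In both cases put
$$K=\bigcap_k\bar U_k,\qquad\Omega=\Big(\bigcap_k\Omega_k\Big)\setminus K.$$
The compact set $K$ has zero $p$-capacity and misses every hole. It is a point if $p>2$. Every neighbourhood of $K$ contains all but finitely many holes, and it contains $\operatorname{supp}V_k$ for all large $k$. Hence $\Omega$ is open.

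Since $K$ has Hausdorff dimension at most $N-p<N-1$, the set $\Omega_0\setminus K$ is connected. A path in it meets only finitely many holes and can be rerouted around them. So $\Omega$ is connected.

Finally, let $u_k$ be $L^p$-normalised eigenfunctions of $(\Omega_k,V_k)$, along a subsequence for which the eigenvalues converge to some $\lambda$. They are bounded in $W^{1,p}$ and in $L^\infty$. A further subsequence converges in $L^p$ to some $u\ne0$, which belongs to every $W_0^{1,p}(\Omega_k)$.

Take smooth $0\le\chi_j\le1$ with $\chi_j=1$ near $K$ and $\chi_j\to0$ in $W^{1,p}$. Then $(1-\chi_j)u\in W_0^{1,p}(\Omega)$, and these functions converge to $u$. So $u\in W_0^{1,p}(\Omega)$.

On each compact subset of $\Omega$ the potentials eventually vanish, and (T1) gives $C^1$ convergence. Therefore $-\Delta_pu=\lambda|u|^{p-2}u$ in $\Omega$, and $\lambda\in\sigma_p(\Omega)$.

For $p<2$, this puts the whole Cantor set in $\sigma_p(\Omega)$. For $p>2$, it gives an eigenvalue in each of $L_1<L_2<\cdots$, and these eigenvalues are at most $\lambda_0+\delta$. ∎
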